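\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{cproof}{\noindent{\it Proof of Claim~\theclaim.}}{\hfill$\diamond$\medskip}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ssi}{\subseteq_i}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{List $4$-Colouring $H$-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the {\sc List $k$-Colouring} problem, each vertex of a graph has a list of colours from $\{1,\ldots,k\}$, and we seek a proper colouring from these lists. A graph is $H$-free if none of its induced subgraphs is isomorphic to $H$. Klimo\v{s}ov\'a et al.\ solved {\sc List $3$-Colouring} in polynomial time for $(P_2+P_5)$-free and for $(P_3+P_4)$-free graphs. We extend their theorem to four colours and determine all graphs $H$ for which the extension holds. Namely, {\sc List $4$-Colouring} is polynomial-time solvable for $H$-free graphs if $H$ is an induced subgraph of $rP_4$, $rP_2+P_5$ or $rP_1+P_3+P_5$ for some $r$, and it is \NP-complete otherwise. With the known results for $k=3$ and $k\geq5$, this classifies {\sc List $k$-Colouring} on $H$-free graphs for every $k$ and every $H$.
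\end{abstract}

\section{Introduction}

A {\it $k$-colouring} of a graph $G=(V,E)$ is a map $\varphi:V\to\{1,\ldots,k\}$ under which the two ends of each edge get different colours. A {\it $k$-list assignment} gives each vertex $u$ a list $L(u)\subseteq\{1,\ldots,k\}$, and $\varphi$ {\it respects} $L$ if $\varphi(u)\in L(u)$ for all $u$. For fixed $k$, the {\sc $k$-Colouring} problem asks whether a given graph has a $k$-colouring. It is a special case of the following problem.

\begin{center}
\fbox{\begin{minipage}{.95\textwidth}
{\sc List $k$-Colouring}\\[2pt]
\begin{tabular}{rl}
{\it Instance:}& a graph $G$ with a $k$-list assignment $L$.\\
{\it Question:}& is $L$ respected by some $k$-colouring of $G$?
\end{tabular}
\end{minipage}}
\end{center}

Both problems are \NP-complete for $k\geq3$, and much work has gone into finding the graphs $H$ for which they become tractable on $H$-free graphs; see the survey~\cite{GJPS}. They stay \NP-complete unless $H$ is a {\it linear forest}, that is, every component of $H$ is a path~\cite{EHK,Ho,LG}. We write $P_t$ for the path on $t$ vertices, $+$ for disjoint union, and $rH$ for the union of $r$ disjoint copies of $H$.

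For $k=3$, Bonomo et al.~\cite{BCMSZ} solved the list problem in polynomial time for $H=P_7$. Klimo\v{s}ov\'a, Mal\'ik, Masa\v{r}\'ik, Novotn\'a, Paulusma and Sl\'ivov\'a~\cite{KMMNPS} did so for $H=P_2+P_5$ and $H=P_3+P_4$, and Chudnovsky, Huang, Spirkl and Zhong~\cite{CHSZ} for $H=rP_3+P_6$. After a quasi-polynomial algorithm of Pilipczuk, Pilipczuk and Rz\k{a}\.zewski~\cite{PPR}, a very recent preprint of Huang and Zhou~\cite{HZ} gives a polynomial algorithm for every path $H$, and hence for every linear forest.

The list problem is also classified for $k\geq5$. For every $k$ it is polynomial-time solvable if $H=rP_1+P_5$~\cite{CGKP,HKLSS} or $H=rP_3$; the latter was proved by Hajebi, Li and Spirkl~\cite{HLS} for $k\leq5$ and by Chudnovsky, Hajebi and Spirkl~\cite{CHS} in general. Every linear forest not contained in one of these graphs contains $P_6$ or $P_2+P_4$, and the problem is \NP-complete for $H=P_6$ if $k\geq4$~\cite{GPS} and for $H=P_2+P_4$ if $k\geq5$~\cite{CGKP}.

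This leaves $k=4$. To our knowledge, {\sc List $4$-Colouring} was open for every linear forest that contains $P_2+P_4$ but not $P_6$, including both graphs of~\cite{KMMNPS}. The same cases were open for {\sc $4$-Colouring}, which is polynomial-time solvable for $H=P_6$~\cite{CSZ} and \NP-complete for $H=P_7$~\cite{Hu}. We settle all of them; see Table~\ref{t-summary}.

\begin{table}[ht]
\centering
\begin{tabular}{c|l|l}
&$H$ is an induced subgraph, for some $r$, of&Reference\\ \hline
$k=3$&$P_r$&\cite{HZ}\\
$k=4$&$rP_4$, \ $rP_2+P_5$ \ or \ $rP_1+P_3+P_5$&this paper\\
$k\geq5$&$rP_3$ \ or \ $rP_1+P_5$&\cite{CHS,CGKP,HLS}
\end{tabular}
\caption{The polynomial cases of {\sc List $k$-Colouring} on $H$-free graphs. All other cases with $k\geq3$ are \NP-complete.}\label{t-summary}
\end{table}

\subsection*{Our Results}

In Section~\ref{s-poly} we strengthen the theorem of~\cite{KMMNPS} in both the number of colours and the graph classes.

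\begin{theorem}\label{t-main}
For every $r\geq1$, {\sc List $4$-Colouring} is polynomial-time solvable for $rP_4$-free graphs, for $(rP_2+P_5)$-free graphs and for $(rP_1+P_3+P_5)$-free graphs.
\end{theorem}

The proof first shrinks the lists until every small configuration that survives has many almost unrelated copies in the input graph. The absence of $H$ then leaves two types of instances, and we reduce both to {\sc $2$-Satisfiability}.

The first step extends a reduction of~\cite{HLS}, which removes the induced $P_3$s whose lists share a colour. It combines the minimax theorem with sampling in set systems of bounded VC-dimension. This combination was used by Bousquet, Lagoutte and Thomass\'e~\cite{BLT}, and is also central in~\cite{HZ}. The reductions to {\sc $2$-Satisfiability} draw on the known roles of majority operations~\cite{FV} and of the Helly property~\cite{CCHS}.

In Section~\ref{s-hard} we show that the graph classes in Theorem~\ref{t-main} are best possible. The hardness does not need lists.

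\begin{theorem}\label{t-hard}
{\sc $4$-Colouring} is \NP-complete for $(P_4+P_5)$-free graphs, for $(P_2+P_3+P_5)$-free graphs and for $(P_3+P_6)$-free graphs.
\end{theorem}

We write $H\ssi H'$ if $H$ is an induced subgraph of $H'$. The resulting classification is derived in Section~\ref{s-cor}.

\begin{corollary}\label{c-main}
If $H\ssi rP_4$, $H\ssi rP_2+P_5$ or $H\ssi rP_1+P_3+P_5$ for some $r$, then {\sc List $4$-Colouring} is polynomial-time solvable for $H$-free graphs; otherwise it is \NP-complete. The same holds for {\sc $4$-Colouring} if we leave out the graphs $H$ with $P_6\ssi H\ssi rP_2+P_6$ for some~$r$.
\end{corollary}

\subsection*{Preliminaries}

For $S\subseteq V$, let $N(S)$ be the set of vertices outside $S$ with a neighbour in $S$, let $N[S]=S\cup N(S)$, and let $L(S)$ be the union of the lists on $S$. Two disjoint sets are {\it complete} ({\it anticomplete}) to each other if all (no) edges between them are present. Two sets {\it cross} if they intersect and neither contains the other. A family is {\it laminar} if no two of its members cross.

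Let $(G,L)$ be an instance of {\sc List $4$-Colouring}. Colourings of $G$ and of its subgraphs are always required to respect $L$. Two lists are {\it complementary} if they are disjoint and both have size~$2$. An edge is {\it real} if the lists of its ends intersect. The following notation always refers to the current lists:
\begin{itemize}
\item $T$ is the set of vertices with a list of size at least $3$;
\item $G_c$, for a colour $c$, is the subgraph induced by $T\cup\{v\mid c\in L(v)\}$;
\item $X$ and $Y$ are the sets of vertices with list $\{1,2\}$ and $\{3,4\}$, respectively, and $Z=V\setminus(X\cup Y)$.
\end{itemize}
Note that a list of size at least $3$ meets every list of size at least $2$.

\section{The Proof of Theorem~\ref{t-main}}\label{s-poly}

We need the following two results. The {\it traces} of a set family on a set $S$ are the intersections of its members with $S$.

\begin{theorem}\label{t-known}
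List colouring is polynomial-time solvable if all lists have size at most~$2$~{\rm\cite{Ed}}. So are {\sc List $4$-Colouring} for $P_5$-free graphs~{\rm\cite{HKLSS}} and, for every $r$, {\sc List $3$-Colouring} for $(rP_3+P_6)$-free graphs~{\rm\cite{CHSZ}}.
\end{theorem}

\begin{theorem}[\cite{VC}]\label{t-vc}
For all $d\geq1$ and $\delta>0$ there is an integer $s$ with the following property. Let $\cF$ be a family of subsets of a finite set $U$ that has, for every $q$, at most $(q+1)^d$ traces on each $q$-element subset. For every probability distribution $\mu$ on $U$ there is a sequence of $s$ elements of $U$ such that, for each $F\in\cF$, the proportion of its terms in $F$ is within $\delta$ of $\mu(F)$.
\end{theorem}

\noindent{\it Outline of the proof.}
We say that an instance whose lists all have size at least $2$ has
\begin{itemize}
\item {\it Type A} if $G_c$ is $P_4$-free for each colour $c$;
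\item {\it Type B} if $G-X$ and $G-Y$ are $P_5$-free and $G[Z]$ is $P_3$-free.
\end{itemize}
In Phase~1 we branch into polynomially many instances. In Phase~2 we show that each of them is covered by Theorem~\ref{t-known} or, up to a permutation of the colours, has one of the two types. Phases~3 and~4 solve arbitrary instances of Types~A and~B, respectively.

\medskip
Fix $H\in\{rP_4,\ rP_2+P_5,\ rP_1+P_3+P_5\}$, and let $(G^0,L^0)$ be an instance in which $G^0$ is $H$-free and has $n$ vertices. We use several propagation rules, some of which are variants of rules in~\cite{KMMNPS}. Each of them clearly preserves the answer. The first two are applied exhaustively after every change made from Phase~2 onwards.

\begin{description}
\item[Rule 1.] If some list is empty, return {\tt no}.
\item[Rule 2.] If $L(u)=\{c\}$, remove $c$ from the lists of the neighbours of $u$ and delete $u$.
\end{description}

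Suppose that we delete vertices or shrink lists, and then apply these rules. None of the graphs $G_c$, $G-X$, $G-Y$, $G[Z]$ gains a vertex, so both types are preserved.

\subsection*{Phase 1. Make small configurations repeatable}

A {\it pattern} is a graph $J$ on at most five vertices in which each vertex $i$ has a {\it label} $\lambda(i)\subseteq\{1,2,3,4\}$ of size at least~$2$. An {\it occurrence} of it in $(G,L)$ is an isomorphism $f$ from $J$ to an induced subgraph of $G$ such that $\lambda(i)\subseteq L(f(i))$ for all $i$. We also call $\lambda(i)$ the label of $f(i)$. Shrinking lists and deleting vertices create no new occurrences. Put $M=3r+45$.

\begin{claim}\label{c-generic}
In polynomial time we can compute polynomially many list assignments $L$, obtained by shrinking $L^0$, such that every colouring of $(G^0,L^0)$ respects one of them, and each of them has the following property.
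\begin{description}
\item[(P)] Some induced subgraph $G^*$ of $G^0$ is partitioned into occurrences in $(G^0,L^0)$, called \emph{copies}, so that every pattern occurring in $(G^0,L)$ has $M$ copies, and every edge between different copies joins vertices with complementary labels.
\end{description}
\end{claim}

\begin{cproof}
Let $\pi_1,\ldots,\pi_m$ be a sequence containing every pattern, up to isomorphism, exactly $M$ times. Put $\varepsilon=1/(20m)$, and let $s$ be a constant specified below. A vertex--colour pair $(v,c)$ {\it hits} an occurrence $f$ if, for some $i$, either $v=f(i)$, or $v$ is adjacent to $f(i)$ and $c\in\lambda(i)$. We perform $m$ rounds. In round $j$ we create the following $n^{O(s)}$ branches from the current lists.

\step{Branching I.} Choose at most $s$ vertices and a colour from the list of each. Reduce each of these lists to the chosen colour, and remove that colour from the lists of the neighbours. Keep the branch only if $\pi_j$ no longer occurs.

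\step{Branching II.} Choose a sequence $\Sigma_j$ of $s$ occurrences of $\pi_j$. Remove $c$ from $L(v)$ whenever $(v,c)$ hits more than $\varepsilon s$ terms of $\Sigma_j$.

\medskip
Let $\varphi$ be a colouring that respects the lists at the start of round $j$. We show that it survives in some branch. If $\pi_j$ does not occur, choose no vertices in Branching~I. Otherwise consider the $0$--$1$ matrix with a row for each vertex $v$, a column for each occurrence $f$ of $\pi_j$, and entry $1$ when $(v,\varphi(v))$ hits $f$.

We bound its traces as in~\cite[Lemma~2.3]{HZ}. The graph $G^0$ is $P_t$-free for $t=2|V(H)|$. The neighbourhoods of the vertices in one colour class of $\varphi$ cannot have all $2^t$ traces on $t$ vertices $y_1,\ldots,y_t$ of a colour class, since the traces $\{y_i,y_{i+1}\}$ would give an induced $P_{2t-1}$. By the Sauer--Shelah lemma, the neighbourhoods in $G^0$ therefore have at most $4(q+1)^{4t}$ traces on any $q$ vertices. The restriction of row $v$ to $q$ columns is determined by $\varphi(v)$ and by the adjacencies and equalities between $v$ and at most $5q$ fixed vertices. The restriction of a column to $q$ rows is determined by the adjacencies and equalities between its at most five vertices and $q$ fixed vertices. Hence both the rows and the columns, viewed as set families, satisfy the hypothesis of Theorem~\ref{t-vc} for some $d$ depending only on $t$. Let $s$ be the integer given by that theorem for $\delta=\varepsilon/4$.

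By the minimax theorem, either some distribution on the rows gives every column an average of at least $\varepsilon/2$, or some distribution on the columns gives every row an average of at most $\varepsilon/2$. In the first case, Theorem~\ref{t-vc} yields at most $s$ pairs $(v,\varphi(v))$ that together hit all occurrences. Choosing them in Branching~I destroys all occurrences and preserves $\varphi$. In the second case, it yields a sequence $\Sigma_j$ of which each pair $(v,\varphi(v))$ hits at most $\varepsilon s$ terms. Then $\varphi$ survives Branching~II.

It remains to prove (P) for an arbitrary final assignment $L$. Consider, in decreasing order, the indices $j$ for which $\pi_j$ occurs in $(G^0,L)$. Each of these rounds used Branching~II. We choose a term $f_j$ of $\Sigma_j$ that is hit by no pair $(v,c)$ in which $v$ is a vertex of an already chosen $f_k$ and $c$ belongs to its label. There are fewer than $20m$ such pairs. For each of them, $c$ was in the list of $v$ at the start of round $k>j$, so the pair hits at most $\varepsilon s$ terms of $\Sigma_j$. Hence $f_j$ exists. The chosen occurrences are disjoint, and an edge between two of them joins vertices with disjoint labels.
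\end{cproof}

\subsection*{Phase 2. Reduce to Types A and B}

Consider one branch, apply Rules~1 and~2, and call the result $(G,L)$. Any set of at most five vertices of $G$, labelled with their lists, has $M$ copies in the $H$-free graph $G^*$. If these lists pairwise intersect, then the copies are pairwise anticomplete. This remains true when further vertices of $G$ are deleted. We use $G^*$ only in the analysis.

If $H=rP_4$, then $(G,L)$ has Type~A, because the lists on an induced $P_4$ of $G_c$ would pairwise intersect. For the other two graphs $H$ we also apply the following rules exhaustively.

\begin{description}
\item[Rule 3.] If $L(u)\not\subseteq L(N(u))$, delete $u$.
\item[Rule 4.] If $a\in T$ and no real edge leaves $N[a]$, decide whether $G[N[a]]$ has a colouring. If so, delete $N[a]$; otherwise return {\tt no}.
\end{description}

Rule~4 takes polynomial time by Theorem~\ref{t-known}: once $a$ is coloured, only three colours are left for $N(a)$, and $G$ is $((r+1)P_3+P_6)$-free. By the same theorem we may assume that there is a vertex $a\in T$, and that $G$, and hence $G^*$, has an induced $P_5$. A {\it $Z$-vertex} of $G^*$ is a vertex whose label is neither $\{1,2\}$ nor $\{3,4\}$.

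\begin{claim}
If $H=rP_2+P_5$, then $(G,L)$ has Type~B after a permutation of the colours.
\end{claim}

\begin{cproof}
Let $u\in N(a)$, and let $R$ be an induced $P_5$ of $G^*$. The copies $a_iu_i$ of the edge $au$ are pairwise anticomplete. At most five of them meet $R$, and at most $r-1$ are anticomplete to $R$. So at least six are disjoint from $R$ and have a neighbour in $R$, necessarily at $u_i$. Thus some $p\in R$ is adjacent to two such vertices $u_i,u_j$. In particular:
\begin{quote}
$(*)$ for every $u\in N(a)$, each induced $P_5$ of $G^*$ has a label complementary to $L(u)$.
\end{quote}
By Rule~3, $a$ has a neighbour $u$, and we may assume that $L(u)=\{1,2\}$. The path $R_0=a_iu_ipu_ja_j$ is induced, and its labels are $L(a)$, $\{1,2\}$ and $\{3,4\}$. Applying $(*)$ to $R_0$ gives $N(a)\subseteq X\cup Y$. By Rule~3, $a$ then has a neighbour in $Y$ as well. By $(*)$, every induced $P_5$ of $G^*$ carries both labels $\{1,2\}$ and $\{3,4\}$. Hence $G-X$ and $G-Y$ are $P_5$-free.

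We show that $Z$ is independent. The path $R_0$ meets at most three copies and is anticomplete to the $Z$-vertices of all other copies. So $G[Z]$ has no real edge, as $r$ of its copies and $R_0$ would induce~$H$. Suppose that it has an edge $zz'$ with complementary lists. By Rule~3 there is a real edge $wz$, and $w\in X\cup Y$. Take $3r$ copies $\{w_i,z_i,z'_i\}$ of $\{w,z,z'\}$ that avoid $R_0$. No $z'_j$ is adjacent to $z_i$ and $z_k$ with $i,j,k$ distinct, since $w_iz_iz'_jz_kw_k$ would be an induced $P_5$ with only one of the labels $\{1,2\}$, $\{3,4\}$. Hence, for every $h$, any $h$ of the edges $z_iz'_i$ are joined by at most $h$ edges. The graph recording which of these edges are joined is thus $2$-degenerate and $3$-colourable. So $r$ of them are pairwise anticomplete, and with $R_0$ they induce $H$, a contradiction.
\end{cproof}

\begin{claim}
If $H=rP_1+P_3+P_5$, then $(G,L)$ has Type~B after a permutation of the colours.
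\end{claim}

\begin{cproof}
The copies of $\{a\}$ are isolated in $G^*$, so $G^*$ is $(P_3+P_5)$-free. By Rule~4, $G$ has an induced path $auw$ with real edges. Its copies $a_iu_iw_i$ are pairwise anticomplete. We first show that, after permuting the colours and deleting at most three copies from $G^*$, the $Z$-vertices induce a $P_3$-free graph.

Suppose that some vertex $p$ is adjacent to two vertices $u_i,u_j$. Then $p$ lies in neither of their copies, and we may assume that $L(u)=\{1,2\}$. Delete the three copies met by the induced path $a_iu_ipu_ja_j$. The remaining $Z$-vertices are anticomplete to this path, so they contain no induced $P_3$.

Now suppose that every vertex is adjacent to at most one $u_i$. Let $R$ be a copy of an induced $P_5$ of $G$. Each $a_iu_iw_i$ has a neighbour in $R$. So some $p\in R$ is adjacent to $w_i$ but not to $u_i$ for at least $(M-5)/5\geq8$ indices $i$. We may assume that $L(w)=\{1,2\}$. Delete $R$, and suppose that the remaining $Z$-vertices contain an induced $P_3$, say $Q$. It is anticomplete to $p$, meets at most three copies and has at most three neighbours $u_i$. Hence, for two of the eight indices, $Q$ is anticomplete to the induced path $u_iw_ipw_ju_j$, a contradiction.

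We now work in what is left of $G^*$. It still has $M-3$ copies of every set of at most five vertices of $G$, so $G[Z]$ is $P_3$-free. Its $Z$-vertices induce a disjoint union of cliques. A clique meets at most two copies, since no three labels are pairwise complementary. So each $Z$-vertex has neighbours in at most one copy other than its own. Suppose that $G-X$ or $G-Y$ has an induced $P_5$. All edges between its copies join $Z$-vertices, so each copy has neighbours in at most five others. Two copies are therefore anticomplete, which contradicts $(P_3+P_5)$-freeness.
\end{cproof}

\subsection*{Phase 3. Solve instances of Type A}

Let $(G,L)$ have Type~A. Together with Rules~1 and~2, we exhaustively apply the following rules, which preserve Type~A.

\begin{description}
\item[Rule 5.] Delete every edge that is not real.
\item[Rule 6.] If $a\in T$ is adjacent to both ends of an edge $uv$ with $L(u)=L(v)$ and $|L(u)|=2$, remove the colours of $L(u)$ from $L(a)$.
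\item[Rule 7.] If two non-adjacent vertices have the same list and the same neighbours, delete one.
\end{description}

Two vertices are {\it linked} if they are adjacent or have complementary lists. Linked vertices get different colours in every colouring.

Let $\cC$ be any non-empty set of components of $G[T]$. We write $N(\cC)$ and $N[\cC]$ for the neighbourhoods of the union of its members. All lists on $N(\cC)$ have size~$2$. For $v\in N(\cC)$, let $\cC(v)$ be the set of members of $\cC$ in which $v$ has a neighbour.

\begin{claim}\label{c-basic}
Let $u,v\in N(\cC)$.
\begin{enumerate}[\rm(i)]
\item If $C\in\cC(u)$ and $u$ has a neighbour outside $N[C]$, in particular if $|\cC(u)|\geq2$, then $u$ is complete to $C$.
\item If $u$ and $v$ are adjacent, then one of $\cC(u),\cC(v)$ contains the other.
\item If $\cC(u)$ and $\cC(v)$ intersect and are different, then $u$ and $v$ are linked. If these sets cross, then $L(u)$ and $L(v)$ are complementary.
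\item If $|\cC(u)|\geq2$ and all vertices $u'$ with $\cC(u')=\cC(u)$ have the same list, then $u$ is the only such vertex.
\end{enumerate}
\end{claim}

\begin{cproof}
Each path below has at most two vertices outside $T$, and their lists intersect. So it lies in some $G_c$ and cannot be induced.

If (i) fails, there is an induced path $puaa'$ with $p\notin N[C]$ and $a,a'\in C$. If (ii) fails, there is an induced path $auva'$ with $a,a'\in T$. For (iii), assume that $\cC(u)\not\subseteq\cC(v)$. By (i), $u$ and $v$ have a common neighbour $a$ in a member of $\cC$. If they are not linked, then $a'uav$ is induced for any $a'$ in a member of $\cC(u)\setminus\cC(v)$. The second assertion of (iii) now follows from (ii).

For (iv), let $u'\neq u$ be such a vertex. By (i) and Rule~6, $u$ and $u'$ are non-adjacent. By Rule~7 some $w$ is adjacent to exactly one of them, say to $u$, and by (i) it lies in no member of $\cC$. For each $a$ in a member of $\cC(u)$, the path $wuau'$ shows that $w$ is adjacent to $a$. As $w$ is not linked to $u'$, (iii) gives $\cC(w)=\cC(u)$. So $L(w)=L(u)$, contrary to Rule~6.
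\end{cproof}

Let $B=\{v\in N(\cC)\mid\cC(v)=\cC\}$. By Claim~\ref{c-basic}(i) and (iii),
\begin{equation}\label{e-link}
\text{if $|\cC|\geq2$, then every vertex of $B$ is linked to every vertex of $N[\cC]\setminus B$.}
\end{equation}

\step{Definition (Pieces).} Suppose that $B\neq N(\cC)$. The {\it maximal sets} are the inclusion-maximal sets among the $\cC(v)$ with $v\in N(\cC)\setminus B$. Partition $\cC$ into {\it groups} by putting two members together if they lie in the same maximal sets. There are at least two groups. The {\it piece} of a group $\cD$ is $N[\cD]$. A {\it hub} is a vertex outside $B$ that lies in more than one piece. By Claim~\ref{c-basic}(ii), every edge of $G[N[\cC]]$ lies in a piece.

\begin{claim}\label{c-pieces}
Let $\cD$ be a group.
\begin{enumerate}[\rm(i)]
\item Its piece has at most two hubs. If it has two, their lists are complementary.
\item For each hub $x$ in the piece, $\cD\subsetneq\cC(x)$, and some $p\in T\setminus N[\cD]$ has $N(p)\cap N[\cD]=B\cup\{x\}$.
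\item If the piece has at most one hub, then some $p\in T\setminus N[\cD]$ has $N(p)\cap N[\cD]=B$.
\item If any hub exists, then every colouring of $G[N[\cC]]$ uses at most one colour on $B$.
\end{enumerate}
\end{claim}

\begin{cproof}
Let $x$ be a hub. As $\cC(x)$ meets two groups, it crosses some maximal set $\cC(y)$. Let $x'\notin B$ satisfy $\cC(x')\supseteq\cC(x)$. Then $\cC(x')$ also crosses $\cC(y)$, so $L(x')=L(x)$ by Claim~\ref{c-basic}(iii). The vertices $x,x'$ have a common neighbour in $T$, so by Rule~6 they are not linked. Hence $\cC(x')=\cC(x)$, and Claim~\ref{c-basic}(iv) gives $x'=x$. Thus $\cC(x)$ is a maximal set, and so a union of at least two groups. Moreover, different hubs have different sets.

The sets of two hubs in one piece therefore cross, which gives (i). A vertex $v\in N(\cD)\setminus B$ that is not a hub has $\cC(v)\subseteq\cD$. So for (ii) we take $p$ in a member of $\cC(x)\setminus\cD$ that is not in the set of the other hub of the piece, if there is one. For (iii) we take $p$ in a member of $\cC\setminus\cD$ that is not in the set of the hub of the piece, if there is one. Finally, the vertices $x$ and $y$ above have a common neighbour in a member of $\cC$. These three vertices are pairwise linked, so (iv) follows from~\eqref{e-link}.
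\end{cproof}

A {\it request} for $\cC$ is a pair $(p,c)$ with $p\in V(G_c)\setminus N[\cC]$. A colouring of $G[N[\cC]]$ {\it grants} it if no neighbour of $p$ gets colour $c$. The next claim is the key to this phase.

\begin{claim}\label{c-majority}
For any three colourings $\psi_1,\psi_2,\psi_3$ of $G[N[\cC]]$, some colouring of $G[N[\cC]]$ grants every request that is granted by at least two of them.
\end{claim}

\begin{cproof}
We use induction on $|\cC|$. Let $\cQ$ be the set of requests granted at least twice. Each vertex of $N(\cC)$ has a {\it majority colour}, which it gets at least twice. Call $u\in N[\cC]$ an {\it $i$-terminal} if it has a neighbour $p$ with $(p,\psi_i(u))\in\cQ$. Then $u\in N(\cC)$, and the two colourings other than $\psi_i$ give $u$ the other colour of its list. By Claim~\ref{c-basic}(i), $u$ is complete to all members of $\cC(u)$.

Keeping $\cQ$ fixed, choose $\psi_1,\psi_2,\psi_3$ with as few terminals as possible, subject to each request in $\cQ$ being granted at least twice. If there is no $i$-terminal for some $i$, then $\psi_i$ is the required colouring. So assume that terminals of all three kinds exist.

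\medskip
{\it We first show that some terminal lies outside $B$.} Suppose not. For $i=1,2,3$, take an $i$-terminal $u_i$ and a corresponding request $(p_i,c_i)$. Let $a$ be a vertex in a member of $\cC$. It is adjacent to every $u_i$ and to no $p_i$.

Suppose that $c_1\in L(u_2)$. Then $u_2$ has colour $c_1$ under $\psi_2$ or $\psi_3$, so $p_1u_2\notin E$. The path $p_1u_1au_2$ lies in $G_{c_1}$, so $u_1u_2\in E$. Hence $\psi_1(u_2)\neq c_1$, which means that $c_2=c_1$. By symmetry, $p_2u_1\notin E$. Now $p_1u_1u_2p_2$ or $au_1p_1p_2$ is an induced $P_4$ of $G_{c_1}$, a contradiction. So $c_i\notin L(u_j)$ whenever $i\neq j$. As there are only four colours, we may assume that $c_i=i$ and $L(u_i)=\{i,4\}$. Any two of the $u_i$ both have colour~$4$ in one of the colourings, so they are non-adjacent.

Suppose that $u_1$ has a neighbour $v$ with $\psi_1(v)=4$. Then $v$ is adjacent to neither $u_2$ nor $u_3$. The path $vu_1au_2$ lies in $G_4$, so $va\in E$. Since $u_2$ is complete to the component of $G[T]$ containing $a$, we have $v\notin T$. Thus $L(v)=\{j,4\}$, where $j\in\{2,3\}$ by Rule~6. Both $\psi_2$ and $\psi_3$ give $v$ colour $j$, so $p_jv\notin E$. But then $p_ju_jav$ is an induced $P_4$ of $G_j$.

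So we may recolour $u_1$ with colour~$4$ in $\psi_1$. As this is its majority colour, no request in $\cQ$ is newly violated. The number of terminals drops, a contradiction.

\medskip
Hence $B\neq N(\cC)$; in particular, the case $|\cC|=1$ is finished. We record one more property:
\begin{equation}\label{e-deep}
\text{if $u$ is an $i$-terminal and $\cC(u)\subsetneq\cC(v)$, then $\psi_j(v)\notin L(u)$ for both $j\neq i$.}
\end{equation}
Indeed, $u$ and $v$ are linked, so $\psi_j(v)\neq\psi_j(u)$. Let $(p,c)$ be a request corresponding to $u$. If $\psi_j(v)=c$, then $uv\in E$ and $pv\notin E$. So $puva$ is an induced $P_4$ of $G_c$ for any $a$ in a member of $\cC(v)\setminus\cC(u)$, which is impossible.

For each group $\cD$, apply the induction hypothesis to the restrictions of $\psi_1,\psi_2,\psi_3$ to its piece. This gives a colouring $\varphi_\cD$ of the piece. It grants all requests in $\cQ$, and also all twice-granted requests at the vertices $p$ of Claim~\ref{c-pieces}. It remains to make the colourings of the pieces agree.

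\step{Case 1:} $B=\emptyset$. By Claim~\ref{c-pieces}(ii), each $\varphi_\cD$ gives the hubs of its piece their majority colours. So the union of the $\varphi_\cD$ is the required colouring.

\step{Case 2:} $B\neq\emptyset$ and there is no hub. By Claim~\ref{c-pieces}(iii), each colour in $\varphi_\cD(B)$ is used on $B$ by at least two of the $\psi_i$. By~\eqref{e-deep}, applied to a terminal outside $B$, there are at most two such colours. If two of the sets $\varphi_\cD(B)$ were incomparable, they would thus be different singletons. All vertices of $B$ would then have the same list, and $|B|=1$ by Claim~\ref{c-basic}(iv). This is impossible, since a vertex has only one majority colour.

So the sets $\varphi_\cD(B)$ form a chain. Colour $B$ by a $\varphi_\cD$ for which this set is smallest, and the rest of each piece by its own colouring. By~\eqref{e-link} the result is a colouring, and it grants $\cQ$.

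\step{Case 3:} $B\neq\emptyset$ and there is a hub. By Claim~\ref{c-pieces}(iv), each $\psi_i$ is constant on $B$. So two of them give $B$ the same colour $\gamma$. Fix a group $\cD$, and let $I$ consist of $B$ and the hubs of its piece. It suffices to colour the piece so that $\cQ$ is granted and $I$ gets its majority colours.

Suppose that all terminals of the piece lie in $I$. The two colourings that give $B$ colour $\gamma$ agree on every hub with $\gamma$ in its list. By Claim~\ref{c-pieces}(i), the piece has at most one other hub. So one of these two colourings, say $\psi_i$, gives all of $I$ its majority colours. Then the piece has no $i$-terminal, and we use $\psi_i$.

Otherwise, by~\eqref{e-deep}, two of the $\psi_i$ colour $I$ from the same set $S$ of two colours. So all majority colours on $I$ lie in $S$. The piece has at most one hub, since two hubs and a vertex of $B$ would be pairwise linked. By Claim~\ref{c-pieces}(ii) and (iii), $\varphi_\cD(B)=\{\gamma\}$ and $\varphi_\cD(I)\subseteq S$. If the piece has a hub $x$, then both $\varphi_\cD(x)$ and the majority colour of $x$ are the single element of $S\setminus\{\gamma\}$. So we use $\varphi_\cD$.
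\end{cproof}

\begin{claim}\label{c-A}
Instances of Type~A can be solved in polynomial time.
\end{claim}

\begin{cproof}
We use recursion on $\kappa=|L(V)|+|L(T)|\leq8$, which no rule increases. We may assume that the rules have been applied, that $G$ is connected and, by Theorem~\ref{t-known}, that $T\neq\emptyset$. Let $\cC$ consist of all components of $G[T]$. If $|\cC|=1$ or $B\neq\emptyset$, we treat $\cC$ as the only group and $N[\cC]$ as the only piece, without hubs. Otherwise we use the groups defined above; by connectivity, each is contained in a maximal set. In both cases, every group has a single member, or some vertex has neighbours in all its members.

Let $W$ consist of the hubs and the vertices outside $N[\cC]$. Their lists have size~$2$, so we regard them as Boolean variables. For each piece, choosing colour $c$ for $p\notin N[\cC]$ amounts to the request $(p,c)$. Choosing a colour for a hub of the piece also amounts to a request, by Claim~\ref{c-pieces}(ii) with $B=\emptyset$.

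A minimal set of requests that cannot be granted together has size at most~$2$. Otherwise we could omit three of its members in turn and apply Claim~\ref{c-majority}. Hence the instance is equivalent to the {\sc $2$-Satisfiability} formula that forbids monochromatic edges in $G[W]$, and forbids each set of at most two choices whose requests cannot be granted together in some piece. To construct this formula, we solve polynomially many instances on pieces $N[\cD]$ with shrunken lists, as follows.

If $|\cD|\geq2$, let $B'\neq\emptyset$ be the set of vertices with neighbours in all members of $\cD$. By~\eqref{e-link} for $\cD$, the sets $B'$ and $N[\cD]\setminus B'$ use disjoint sets of colours. For each non-empty $S\subseteq L(V)$, we try to colour $B'$ from $S$ using Theorem~\ref{t-known}, and $N[\cD]\setminus B'$ from $L(V)\setminus S$ by recursion.

Now let $\cD=\{C\}$. If $|C|=1$, we try each colour for $C$ and use Theorem~\ref{t-known}. Otherwise the connected $P_4$-free graph $C$ has a partition into two non-empty sets $C_1,C_2$ that are complete to each other~\cite{Se}. For each partition of $L(T)$ into non-empty sets $S_1,S_2$, we restrict the lists on $C_i$ to $S_i$ and recurse. At most one $S_i$ has three colours, so $|L(T)|$ drops.

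Each call makes polynomially many recursive calls, all on instances of Type~A with smaller $\kappa$.
\end{cproof}

\subsection*{Phase 4. Solve instances of Type B}

Let $(G,L)$ have Type~B. Every statement about $X$ and the colours $1,2$ in this phase has a counterpart for $Y$ and the colours $3,4$, which we use as well. We first apply Rules~1, 2 and~8 exhaustively.

\begin{description}
\item[Rule 8.] If $G[X]$ is not bipartite, return {\tt no}. If $z\in Z$ has neighbours on both sides of a component of $G[X]$, remove $1$ and $2$ from $L(z)$.
\end{description}

Every list on $Z$ contains $1$ or $2$, so afterwards no vertex of $Z$ has neighbours on both sides of a component of $G[X]$. In this phase, a {\it clique} means a component of $G[Z]$. We return {\tt no} if a clique has more than four vertices. Next we delete all edges between $X$ and $Y$. We then apply Rule~9, and finally Rule~10 exhaustively.

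\begin{description}
\item[Rule 9.] In each component of $G[X]$ that has an edge, identify each side into a single vertex.
\item[Rule 10.] If $x,x'\in X$ are distinct and $N(x)\subseteq N(x')$, delete $x$.
\end{description}

\begin{claim}
Rule~9 preserves Type~B.
\end{claim}

\begin{cproof}
Let a component $D$ be replaced by an edge $e\bar e$, and suppose that this creates an induced $P_5$, say $Q$, in $G-Y$. We show that $G-Y$ already had an induced path on at least five vertices.

Suppose that $Q$ contains $e$ and $\bar e$. If this edge has two neighbours on $Q$, replace it by the interior of a shortest path through $D$ between them. If it has one neighbour on $Q$, replace it by an edge of $D$ with an end adjacent to that neighbour.

Now suppose that $Q$ contains $e$ only. If some vertex identified into $e$ is adjacent to all neighbours of $e$ on $Q$, use it in place of $e$. Otherwise $e$ has two neighbours on $Q$. They attach to the same side of $D$ and have no common neighbour in $D$. So a shortest path through $D$ between them has at least five vertices.
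\end{cproof}

Each component of $G[X]$ is now a {\it singleton} or an edge whose ends have no common neighbour. A {\it gadget} is a component of $G-Y$ or of $G-X$; a component of both is counted twice. The {\it core} of a gadget is its set of vertices outside $Z$. Every clique lies in exactly two gadgets. A gadget is {\it large} if it contains at least three cliques.

\begin{claim}\label{c-gadget}
A large gadget has a clique $K_0$ such that every other clique $K$ in it is complete to a non-empty subset $N_K$ of the core and anticomplete to the rest of the core. Moreover, either all sets $N_K$ are equal, or the core has an edge $e\bar e$ and a set $S$ of singletons such that each $N_K$ is $S\cup\{e\}$ or $S\cup\{\bar e\}$.
\end{claim}

\begin{cproof}
We work inside the gadget, which is connected and $P_5$-free. A core vertex {\it splits} a clique if it has both a neighbour and a non-neighbour in it. No vertex splits two cliques, as it would be the middle of an induced $P_5$. The core has at most one edge, since a shortest path between two such edges would extend at both ends to an induced path on at least five vertices. We call this edge $e\bar e$ if it exists.

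Let $D$ be a component of the core that is adjacent to as many cliques as possible. Then $D$ is adjacent to all cliques. Otherwise, some component $D'$ is adjacent to a clique $K$ adjacent to $D$ and to a clique $K'$ not adjacent to $D$. By the choice of $D$, some clique $K''$ is adjacent to $D$ but not to $D'$. Then $K''\cup D\cup K\cup D'\cup K'$ contains an induced $P_5$.

\step{Case 1:} some singleton $x$ has a neighbour in every clique. Let $K_0$ be the clique split by $x$. If there is none, let it be the clique split by $e$, and failing that any clique. The union $Z'$ of the other cliques is complete to $x$.

Let $x'\neq x$ be a singleton with a neighbour $z$ in a clique $K\neq K_0$. By Rule~10, $x'$ has a neighbour $p$ that is not adjacent to $x$, so $p\in K_0$. For each $w\in Z'\setminus K$, the path $px'zxw$ forces the edge $x'w$. As $Z'$ contains at least two cliques, repeating this argument shows that $x'$ is complete to $Z'$.

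We are done unless $e$ or $\bar e$ has a neighbour $z\in Z'$. In that case, the same argument with the path $\bar eezxw$ or $e\bar ezxw$ shows that each vertex of $Z'$ is adjacent to exactly one of $e,\bar e$. Suppose that one of them, and hence both, splits a clique $K\neq K_0$. Then neither splits $K_0$, so one of them, say $e'$, is anticomplete to $K_0$. By the choice of $K_0$, it is split by $x$. Now two vertices of $K_0$, the vertex $x$, a vertex of $K$ and $e'$ induce a $P_5$, a contradiction.

\step{Case 2:} no singleton has a neighbour in every clique. Then $D=\{e,\bar e\}$. If $e$ splits $K$ and $\bar e$ splits $K'\neq K$, then $\bar e$ is anticomplete to $K$ and $e$ to $K'$, which gives an induced $P_6$. So we can choose $K_0$ such that each other clique is complete to one of $e,\bar e$ and anticomplete to the other.

Suppose that a singleton $x$ has a neighbour $z$ in a clique $K\neq K_0$, where $K$ is complete to $e$, say. Some clique $K'$ is anticomplete to $x$, and some $w\in K'$ is adjacent to $e$ or $\bar e$. By Rule~10, $x$ has a neighbour $p$ that is not adjacent to $e$, and $p\in Z\setminus(K\cup K')$. Then $pxzew$ or $xze\bar ew$ is an induced $P_5$. Hence each $N_K$ is $\{e\}$ or $\{\bar e\}$.
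\end{cproof}

By Rule~10, the singletons in a core have distinct neighbourhoods. So there are at most $2^8$ of them in a gadget with at most two cliques and, by Claim~\ref{c-gadget}, at most $2^5$ in a large gadget. Thus all cores have bounded size.

\step{Definition (The network).} We form a constraint network with a variable $v$ for each gadget. Its domain $\Omega_v$ is the set of colourings of the core. Each clique gives a constraint between its two gadgets, which allows the pairs of values that extend to the clique. The network has a solution if and only if $(G,L)$ has a colouring.

For a large gadget $v$ of $G-Y$, let $\cF_v$ consist of $\emptyset$, $\Omega_v$ and three sets for each $K\neq K_0$: the values that colour all of $N_K$ with $1$, those that colour all of $N_K$ with $2$, and the union of these two sets. This family is laminar by Claim~\ref{c-gadget}. Indeed, if $S\neq\emptyset$, then $S\cup\{e\}$ and $S\cup\{\bar e\}$ are never both monochromatic, and if $S=\emptyset$, then they define the same three sets. For a gadget that is not large, let $\cF_v=\{\emptyset,\Omega_v\}$.

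Let $R$ be a constraint between $v$ and $w$. For $F\subseteq\Omega_v$, let $R(F)$ be the set of values of $w$ that are allowed with some value in $F$. The end of $R$ at $w$ is {\it tame} if there are disjoint sets $A_1,A_2$ with $A_1,A_2,A_1\cup A_2\in\cF_w$ such that
\[
R(F)\in\{\emptyset,\ A_1,\ A_2,\ A_1\cup A_2,\ \Omega_w\}\quad\text{for all }F\subseteq\Omega_v.
\]
At a large gadget, the end of each clique $K\neq K_0$ is tame. This is because only the set of colours on $N_K$ matters to $K$, and if both colours are acceptable together, then so is each one alone.

We eliminate, one at a time, the variables of gadgets with exactly two cliques, by composing their two constraints. This may create loops. If both ends at such a variable belong to one loop, we test and remove that isolated part of the network. Composition preserves tameness at the remaining ends. So in the resulting network every variable has at most one end that is not tame.

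\begin{claim}\label{c-B}
This network, and hence every instance of Type~B, can be solved in polynomial time.
\end{claim}

\begin{cproof}
Regard a constraint with exactly one tame end as an arc directed towards that end. Every variable has out-degree at most~$1$, so the directed cycles, including loops, are disjoint.

Introduce a Boolean variable $[v\in F]$ for every $v$ and $F\in\cF_v$. For each single variable, each single constraint and each directed cycle of the network, write down all clauses with at most two literals, over the corresponding Boolean variables, that hold in all its solutions. This takes polynomial time, using dynamic programming along each cycle. A solution of the network satisfies the resulting formula.

Conversely, take a satisfying assignment. For each $v$, the sets $F$ for which $[v\in F]$ is true include $\Omega_v$, are non-empty and pairwise intersect. By laminarity there is a smallest one, $F_v$. We find a solution that takes each value from $F_v$.

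Let $R$ be a constraint between $v$ and $w$ with two tame ends, and let $\alpha\in F_v$. Put $A'=R(\{\alpha\})\in\cF_w$, and let $A\in\cF_v$ be the set of values allowed with some value outside $A'$. The formula contains the clause $[v\in A]\vee[w\in A']$. As $\alpha\notin A$, we get $F_w\subseteq A'$. So $R$ holds for every choice of values from $F_v$ and $F_w$.

If $R$ has no tame end, then $v\neq w$. It allows some pair in $F_v\times F_w$, as otherwise the formula would contain $\neg[v\in F_v]\vee\neg[w\in F_w]$. Choose such a pair. These constraints form a matching, and their variables have no outgoing arc. Give each other variable $v$ without an outgoing arc any value in $F_v$.

For an arc $R$ from $v$ to $w$, the clause $\neg[v\in F_v]\vee[w\in R(F_v)]$ gives $F_w\subseteq R(F_v)$. So once $w$ has a value, we can choose a suitable value for $v$. It therefore suffices to solve each directed cycle; the remaining values can then be chosen backwards along the arcs.

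Suppose that the cycle has an arc $R$ from $v$ to $w$ and a value $\alpha\in F_v$ with $F_w\subseteq R(\{\alpha\})$. Then we give $v$ the value $\alpha$ and go backwards around the cycle.

Otherwise consider any arc $R$ of the cycle, from $v$ to $w$, with the sets $A_1,A_2$ of its tame end. The sets $R(\{\alpha\})$ with $\alpha\in F_v$ cover $F_w$, but none contains it. So $F_w\subseteq R(F_v)\subseteq A_1\cup A_2$, and $F_w$ meets both $A_1$ and $A_2$. By laminarity, $F_w=A_1\cup A_2=R(F_v)$. Now fix $v$ on the cycle. Since $\neg[v\in F_v]$ is not a clause, the cycle has a solution whose value at $v$ lies in $F_v$. Following the arcs, we see that its value at every $w$ lies in $F_w$.
\end{cproof}

Phase~1 creates polynomially many branches, and $(G^0,L^0)$ is a yes-instance if and only if one of them is. After Phase~2, each branch is solved by Theorem~\ref{t-known}, Claim~\ref{c-A} or Claim~\ref{c-B}; the type and the permutation of the colours can be found by brute force. This proves Theorem~\ref{t-main}.\qed

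\section{The Proof of Theorem~\ref{t-hard}}\label{s-hard}

Membership in \NP{} is clear. We give two constructions of list instances $(G,L)$. As in~\cite{CGKP,GPS}, we destroy induced paths by adding edges between vertices with disjoint lists. We then remove the lists by adding a {\it palette}: a clique with a vertex $q_c$ for each colour $c$, where $q_c$ is also adjacent to all vertices whose list lacks $c$. The new graph is $4$-colourable if and only if $(G,L)$ has a colouring. Let $U_c=\{v\in V(G)\mid c\in L(v)\}$. If one component of an induced subgraph contains $q_c$, then all its other components lie in $U_c$.

\subsection*{The case $H=P_4+P_5$}

Take an instance of {\sc $3$-Satisfiability}, and add variables $t$ and $f$ that are required to be true and false, respectively. Using a new variable $d$ each time, replace each all-positive clause $\ell_1\vee\ell_2\vee\ell_3$ by $(\ell_1\vee\ell_2\vee\neg d)\wedge(d\vee\ell_3\vee\neg t)$, and each all-negative one by $(\ell_1\vee\ell_2\vee d)\wedge(\neg d\vee\ell_3\vee f)$. This preserves satisfiability. Every clause now has the form $\neg v_1\vee v_2\vee\ell$, where $\ell$ is a literal of a variable $v_3$.

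Let $Y$ contain a vertex for each variable, with list $\{3,4\}$, where colour~$3$ means true. We reduce the lists of $t$ and $f$ to $\{3\}$ and $\{4\}$, keeping them in $Y$. For each clause add a path $s\,x\,a\,x'\,s'$ with lists
\[
\{2,3\},\quad\{1,2\},\quad\{1,2,c\},\quad\{1,2\},\quad\{1,4\},
\]
where $c$ is the colour of $v_3$ that makes $\ell$ false. Add the edges $sv_1$, $s'v_2$ and $av_3$. Let $S$, $S'$ and $A$ be the sets of all vertices $s$, $s'$ and $a$, respectively, and let $X$ consist of all vertices $x$ and $x'$. Make $X$ complete to $Y$, and $S$ complete to $S'$.

If a clause is false, then $s,x,x',s'$ are forced to take colours $2,1,2,1$, and $a$ has no colour left. If its first, second or third literal is true, then its path can be coloured $(3,2,1,2,1)$, $(2,1,2,1,4)$ or $(2,1,c,2,1)$, respectively. So the reduction is correct.

The sets $A\cup X\cup S$ and $A\cup X\cup S'$ induce disjoint unions of $P_4$s. The sets $A\cup X$, $A\cup Y\cup S$ and $A\cup Y\cup S'$ induce disjoint unions of stars. The set $A\cup S\cup S'$ induces a $P_4$-free graph.

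Suppose that there is an induced $P_4+P_5$, and first assume that it avoids the palette. Its $P_5$ meets both $X$ and $Y$, or both $S$ and $S'$. In the first case, the $P_4$ lies in $A\cup S\cup S'$. In the second case, the $P_5$ also meets $X\cup Y$, so the $P_4$ lies in $A\cup X$ or in $A\cup Y$. All of these are impossible.

So one component contains some $q_c$, and the other lies in $U_c$. As $U_3$ and $U_4$ induce unions of stars, either $c=1$ and the other component is a path $xax's'$, or $c=2$ and it is a path $sxax'$. In both cases, every neighbour of $q_c$ has a neighbour on this path, a contradiction.

\subsection*{The cases $H=P_2+P_3+P_5$ and $H=P_3+P_6$}

We reduce from {\sc Not-All-Equal $3$-Satisfiability} with positive literals, which is \NP-complete~\cite{Sc}. Here the colours are $0,1,2,3$, taken modulo~$4$. We use four classes of vertices $V_0,\ldots,V_3$. A vertex of $V_i$ has list $\{i,i+1\}$. It is {\it low} if it gets colour $i$ and {\it high} if it gets colour $i+1$.

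Each variable is a vertex of $V_1$. For each clause, with variables $v_0,v_1,v_2$, add a vertex $a^+$ with list $\{1,2,3\}$ and a vertex $a^-$ with list $\{0,1,2\}$. Let $A$ be the set of all these vertices. For each $j\in\{0,1,2\}$ and each sign, add a {\it wire}. This is a path on three to six vertices from $v_j$ to a vertex $u_j^\pm\in V_j$, all of whose vertices except $v_j$ are new. The class index rises by one at each step for the sign $+$, and falls by one at each step for the sign $-$. Join $u_j^\pm$ to $a^\pm$. Finally, make {\it opposite} classes $V_i$ and $V_{i+2}$ complete to each other.

A high variable forces its rising wires to be high, and a low variable forces its falling wires to be low. Conversely, every wire can be given the state of its variable. The vertex $a^+$ has no available colour exactly when its three neighbours are high, and $a^-$ has none exactly when its three neighbours are low. So the reduction is correct. The graph $G$ has three further properties.

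\begin{enumerate}[(a)]
\item {\it Each set $A\cup V_i$ induces a graph of maximum degree at most $1$.}
\item {\it Every path on five vertices meets two opposite classes.} This is clear if it uses an edge between opposite classes or three consecutive vertices of a wire. Otherwise its middle vertex lies in $A$, and its other vertices are the last two vertices of two wires of the same sign. These wires end in different classes, so the path meets at least three classes.
\item {\it Each set $A\cup V_i\cup V_{i+2}$ induces a $P_6$-free graph.} Within this set, the neighbours of a vertex of $A$ form a clique. So the interior of an induced path lies in the complete bipartite graph on $V_i\cup V_{i+2}$.
\end{enumerate}

Suppose that an induced copy of $H$ avoids the palette. By (b), its longest component meets opposite classes $V_i,V_{i+2}$. So the other components lie in $A\cup V_{i+1}\cup V_{i+3}$. By (a), the component $P_3$ meets both $V_{i+1}$ and $V_{i+3}$. If $H=P_2+P_3+P_5$, then the component $P_2$ lies in the independent set $A$, which is impossible. If $H=P_3+P_6$, then the $P_6$ lies in $A\cup V_i\cup V_{i+2}$, contrary to (c).

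So some component $R$ contains a vertex $q_c$, and the others lie in $U_c\subseteq A\cup V_{c-1}\cup V_c$. By (b), $R$ is the longest component. By (a), the component $P_3$ meets both $V_{c-1}$ and $V_c$. Hence all vertices of $V_{c+1}\cup V_{c+2}$ and all other palette vertices have a neighbour in it. So a neighbour of $q_c$ on $R$ lies in $A$, which gives $c\in\{0,3\}$. However, $U_0$ and $U_3$ induce graphs of maximum degree at most~$1$, because the variables, and the predecessors of the vertices $u_0^-$ and $u_2^+$ on their wires, all lie in $V_1$. This contradiction proves Theorem~\ref{t-hard}.\qed

\section{The Proof of Corollary~\ref{c-main}}\label{s-cor}

The polynomial cases follow from Theorem~\ref{t-main}. Let $H$ be any other graph. If $H$ is not a linear forest, or if $P_7\ssi H$, then {\sc $4$-Colouring} is \NP-complete~\cite{EHK,Ho,Hu,LG}. Otherwise, as $H$ is contained in no $rP_4$, its longest component is $P_5$ or $P_6$.

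Let this component be $P_5$, and write $H=H'+P_5$. Since $H'$ is contained in no $rP_2$ and no $rP_1+P_3$, it contains $P_4$ or $P_2+P_3$. So {\sc $4$-Colouring} is \NP-complete by Theorem~\ref{t-hard}.

Now let $H=H'+P_6$. Then {\sc List $4$-Colouring} is \NP-complete~\cite{GPS}. Unless $H'\ssi rP_2$ for some $r$, we have $P_3+P_6\ssi H$, and {\sc $4$-Colouring} is \NP-complete by Theorem~\ref{t-hard}.\qed

\section{Conclusions}

Corollary~\ref{c-main} supplies the last row of Table~\ref{t-summary}. In particular, unless $\mathsf{P}=\NP$, four is the largest number of colours for which the list problem is tractable on $(P_2+P_5)$-free or $(P_3+P_4)$-free graphs. The exponents of our algorithms are very large, mainly because of Phase~1, and we have not tried to reduce them.

Without lists, the classification is not yet complete. Our results settle {\sc $4$-Colouring} for $H=P_2+P_4$, the last of the three six-vertex cases listed as open in~\cite{KMMNPS}. They do not settle it when $P_1+P_6\ssi H\ssi rP_2+P_6$. The list problem is \NP-complete there, so a polynomial algorithm would have to use how the lists arise, as in~\cite{CSZ}. By the results discussed in the introduction and the hardness results of~\cite{CHSZ,HLS,Hu,Rz}, the only other open cases of {\sc $k$-Colouring} on $H$-free graphs have $k=5$ and $P_2+P_4\ssi H\ssi rP_3+P_4$.

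\begin{thebibliography}{99}\small
\bibitem{BCMSZ} F.~Bonomo, M.~Chudnovsky, P.~Maceli, O.~Schaudt, M.~Stein and M.~Zhong. Three-coloring and list three-coloring of graphs without induced paths on seven vertices. {\it Combinatorica} 38, 2018.
\bibitem{BLT} N.~Bousquet, A.~Lagoutte and S.~Thomass\'e. Clique versus independent set. {\it European J. Combin.} 40, 2014.
\bibitem{CCHS} V.~Chepoi, N.~Creignou, M.~Hermann and G.~Salzer. The Helly property and satisfiability of Boolean formulas defined on set families. {\it European J. Combin.} 31, 2010.
\bibitem{CHS} M.~Chudnovsky, S.~Hajebi and S.~Spirkl. List-$k$-coloring $H$-free graphs for all $k>4$. {\it Combinatorica} 44, 2024.
\bibitem{CHSZ} M.~Chudnovsky, S.~Huang, S.~Spirkl and M.~Zhong. List $3$-coloring graphs with no induced $P_6+rP_3$. {\it Algorithmica} 83, 2021.
\bibitem{CSZ} M.~Chudnovsky, S.~Spirkl and M.~Zhong. Four-coloring $P_6$-free graphs. {\it Proc. SODA 2019}.
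\bibitem{CGKP} J.-F.~Couturier, P.~A.~Golovach, D.~Kratsch and D.~Paulusma. List coloring in the absence of a linear forest. {\it Algorithmica} 71, 2015.
\bibitem{Ed} K.~Edwards. The complexity of colouring problems on dense graphs. {\it Theoret. Comput. Sci.} 43, 1986.
\bibitem{EHK} T.~Emden-Weinert, S.~Hougardy and B.~Kreuter. Uniquely colourable graphs and the hardness of colouring graphs of large girth. {\it Combin. Probab. Comput.} 7, 1998.
\bibitem{FV} T.~Feder and M.~Y.~Vardi. The computational structure of monotone monadic SNP and constraint satisfaction. {\it SIAM J. Comput.} 28, 1998.
\bibitem{GJPS} P.~A.~Golovach, M.~Johnson, D.~Paulusma and J.~Song. A survey on the computational complexity of coloring graphs with forbidden subgraphs. {\it J. Graph Theory} 84, 2017.
\bibitem{GPS} P.~A.~Golovach, D.~Paulusma and J.~Song. Closing complexity gaps for coloring problems on $H$-free graphs. {\it Inform. and Comput.} 237, 2014.
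\bibitem{HLS} S.~Hajebi, Y.~Li and S.~Spirkl. Complexity dichotomy for List-$5$-Coloring with a forbidden induced subgraph. {\it SIAM J. Discrete Math.} 36, 2022.
\bibitem{HKLSS} C.~T.~Ho\`ang, M.~Kami\'nski, V.~Lozin, J.~Sawada and X.~Shu. Deciding $k$-colorability of $P_5$-free graphs in polynomial time. {\it Algorithmica} 57, 2010.
\bibitem{Ho} I.~Holyer. The NP-completeness of edge-coloring. {\it SIAM J. Comput.} 10, 1981.
\bibitem{Hu} S.~Huang. Improved complexity results on $k$-coloring $P_t$-free graphs. {\it European J. Combin.} 51, 2016.
\bibitem{HZ} S.~Huang and Y.~Zhou. List $3$-coloring graphs with no long induced paths. arXiv:2612.45155, 2026.
\bibitem{KMMNPS} T.~Klimo\v{s}ov\'a, J.~Mal\'ik, T.~Masa\v{r}\'ik, J.~Novotn\'a, D.~Paulusma and V.~Sl\'ivov\'a. Colouring $(P_r+P_s)$-free graphs. {\it Algorithmica} 82, 2020. arXiv:1804.11091.
\bibitem{LG} D.~Leven and Z.~Galil. NP completeness of finding the chromatic index of regular graphs. {\it J. Algorithms} 4, 1983.
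\bibitem{PPR} M.~Pilipczuk, M.~Pilipczuk and P.~Rz\k{a}\.zewski. Quasi-polynomial-time algorithm for Independent Set in $P_t$-free graphs via shrinking the space of induced paths. {\it Proc. SOSA 2021}.
\bibitem{Rz} P.~Rz\k{a}\.zewski. Parameterized complexity of $k$-Coloring in graphs with no long induced paths. arXiv:2608.17835, 2026.
\bibitem{Sc} T.~J.~Schaefer. The complexity of satisfiability problems. {\it Proc. STOC 1978}.
\bibitem{Se} D.~Seinsche. On a property of the class of $n$-colorable graphs. {\it J. Combin. Theory Ser. B} 16, 1974.
\bibitem{VC} V.~N.~Vapnik and A.~Ya.~Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. {\it Theory Probab. Appl.} 16, 1971.
\end{thebibliography}

\end{document}
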